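\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theo]{Definition}
\newtheorem{notn}[theo]{Notation}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Curves and horocycles in variable curvature]{Equidistribution of smooth curves under geodesic flow in variable negative curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

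\begin{abstract}
Consider the smooth metrics on a closed $n$-manifold, $n\geq3$, whose curvature is negative and pinched by a constant depending only on $n$. For $n=3$, strict $1/4$-pinching is enough. We prove that for an open and dense set of such metrics, every $C^2$-curve in the unit tangent bundle which is almost nowhere tangent to the weak stable foliation becomes equidistributed under the geodesic flow. No averaging in time is needed, and there are no exceptional curves.

In constant curvature Shah derived the corresponding statement from Ratner's theorem. Its place is taken here by a rigidity theorem for one-dimensional horocycles in variable curvature: every invariant measure projects to the Liouville measure.
\end{abstract}

\subjclass[2020]{37D40 (Primary); 37A17, 37C40, 53C24 (Secondary)}
\keywords{Equidistribution, geodesic flow, variable curvature, horocycle, measure rigidity}

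\maketitle

\section{Introduction}

Let $M$ be a closed connected manifold of dimension $n=d+1\geq3$ with a smooth metric of sectional curvature $K<0$. Let $\{g_t\}$ be the geodesic flow on $X=T^1(M)$, let $\mu$ be the Liouville probability measure, and let $TX=E^u\oplus E^0\oplus E^s$ be the Anosov splitting. Let $I$ be a compact interval of positive length and $\psi\in C^2(I,X)$. We write $v(s)$ for the $E^u$-component of $\psi'(s)$, and assume that
\begin{equation}\label{eq:trans}
v(s)\neq0\quad\text{for Lebesgue a.e. }s\in I.
\end{equation}
For instance, $\psi$ may be any immersed arc of unit vectors based at one point.

\begin{theo}\label{thm:basic}
There are constants $b_n\in(1,2]$, with $b_3=2$, for which the following holds. Let $\cM$ be the space of smooth metrics on $M$ which satisfy $-b_n^2<K<-1$ after rescaling, with the $C^\infty$ topology. Then $\cM$ has an open dense subset $\cU$ such that for every metric in $\cU$, every $\psi$ as above and every $f\in C(X)$,
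\[
\frac1{\abs I}\int_If(g_t\psi(s))\,ds\xrightarrow{t\to\infty}\int_Xf\,d\mu .
\]
\end{theo}

For hyperbolic manifolds of finite volume this convergence was proved by Shah, first for analytic curves \cite{Sh1} and then for $C^n$-curves \cite{Sh2}. He assumes in addition that the image of the curve at infinity meets each of countably many subspheres in a null set. His theorems have been extended to many homogeneous spaces; see \cite{Ya,SW} and the references there. These results rest on Ratner's classification of measures invariant under unipotent flows \cite{Ra}. In variable curvature the corresponding results are classical for surfaces and for full horospheres \cite{Ma,BM}, where they follow from mixing. Mixing gives no information on an individual curve when $n\geq3$, and we know of no earlier result on the problem for a metric which is not locally symmetric.

The constant $b_n$ depends neither on $M$ nor on the derivatives of the curvature. So Theorem~\ref{thm:basic} applies to the manifolds of Gromov and Thurston \cite{GT}, which carry no hyperbolic metric. Some metrics have to be excluded, since a closed totally geodesic surface traps curves. We do not describe the limits for metrics outside $\cU$, and our proof does not cover constant curvature. For $n\geq4$ the constant $b_n$ that we obtain is close to $1$.

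The convergence is stable under perturbation of the curve, and it has a pointwise counterpart.

\begin{theo}\label{thm:robust}
Let the metric belong to $\cU$ and let $\psi$ be as above. If $\psi_j\to\psi$ in $C^2(I,X)$ and $t_j\to\infty$, then
\[
\frac1{\abs I}\int_If(g_{t_j}\psi_j(s))\,ds\xrightarrow{j\to\infty}\int_Xf\,d\mu,\quad\forall f\in C(X).
\]
\end{theo}

\begin{cor}\label{cor:birkhoff}
Under the same hypotheses, the orbit $\{g_t\psi(s)\}_{t\geq0}$ is equidistributed with respect to $\mu$ for a.e.\ $s\in I$. In particular $\psi(I)$ lies in no proper closed invariant subset of $X$.
\end{cor}

\subsection{Horocycles in variable curvature}

Under strict $1/4$-pinching, each strong unstable leaf $W(x)$ is an affine space on which the geodesic flow acts by affine maps (see \S\ref{sec:affine}). We call the straight lines in these leaves \emph{horocycles}. They are the projections of the orbits of the flow
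\[
\phi_u(x,v)=(x+uv,\,v)
\]
on $E^u\smallsetminus0$. In constant curvature they are the usual horocycles. Let $Y_1$ be the bundle of lines in $E^u$. We say that a measure on $Y_1$ is \emph{horocycle invariant} if its lift to $E^u\smallsetminus0$, formed with the Haar measure of $\R^\times$ on the fibres, is invariant under $\{\phi_u\}$.

\begin{theo}\label{thm:main}
Let the metric belong to $\cU$. Then every horocycle invariant probability measure on $Y_1$ projects to $\mu$. Moreover, for every $f\in C(X)$,
\begin{equation}\label{eq:horo}
\frac1T\int_0^Tf(x+uv)\,du\xrightarrow{T\to\infty}\int_Xf\,d\mu ,
\end{equation}
uniformly over $x\in X$ and unit vectors $v\in E^u_x$.
\end{theo}

Measure rigidity for non-homogeneous hyperbolic systems has been developed, starting from the method of Eskin and Mirzakhani \cite{EM}, by Katz \cite{Ka}, by Eskin, Potrie and Zhang \cite{EPZ}, and by Brown, Eskin, Filip and Rodriguez Hertz \cite{BEFR}, among others. Those theorems concern measures invariant under the hyperbolic dynamics, and so bear on time averages. The measures in Theorem~\ref{thm:main} are not assumed to be invariant under $\{g_t\}$, and we do not use those results.

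Our model is Ratner's study of the slow divergence of nearby orbits, expressed through leafwise measures as in Lindenstrauss \cite{Li}. Two features of the homogeneous case are lost. The first is that nearby horocycles diverge polynomially. We show that their divergence is a polynomial plus one explicit non-smooth function $\Theta$. This is a template in the sense of Tsujii and Zhang \cite{TZ}, whose work on three-dimensional flows introduced such functions into the study of mixing; see also \cite{EPZ}. We prove that for a generic metric these sums have small zero sets. That the Anosov splitting is generically not smooth goes back to Hasselblatt \cite{Ha}.

The second feature is that translation along a horocycle is an isometry of the leaf. Here it distorts the leaf without bound, and leafwise measures can be compared only at the sparse set of places where the distortion happens to be bounded. We show by mass transport that at most scales this set has nearly full dimension. It therefore cannot be concentrated on the zero set of the divergence.

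\section{Affine leaves and growth properties of holonomy}\label{sec:affine}

From now on $-b^2<K<-1$, where $b<2$. We put
\[
\bar b=\max(b,3/2),\qquad\alpha=\tfrac13(2/\bar b-1),\qquad
\epsilon=\begin{cases}0&\text{if }d=2,\\ b-1&\text{if }d\geq3.\end{cases}
\]
We regard $E^u_x\oplus E^s_x$ as the space of normal Jacobi fields along the geodesic of $x$. Then $E^u=\{J'=U^+J\}$ and $E^s=\{J'=-U^-J\}$, where the symmetric operators $U^\pm$ lie between $1$ and $b$. We give $E^u$ the norm $\abs{J(0)}$ and write $D_t=Dg_t|_{E^u}$. Thus
\begin{equation}\label{eq:rates}
e^t\abs z\leq\abs{D_tz}\leq e^{bt}\abs z,\quad\forall t\geq0.
\end{equation}
The Wronskian identifies $E^s$ with $(E^u)^*$ equivariantly, by $J\mapsto J'-U^+J$. Fibres over nearby points are compared by local trivializations. We use two known facts.

\smallskip
(F1) \cite{Ha} The bundles $E^u$ and $E^s$ are of class $C^{1+2\alpha}$. Hence so are $U^\pm$ and the local holonomies of the weak foliations.

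(F2) \cite{Sa,KS} The formula $\Phi_x^{-1}=\lim_{t\to\infty}D_t\circ\exp_{g_{-t}x}^{-1}\circ\, g_{-t}$, where $\exp$ is the exponential map of the leaf, defines smooth diffeomorphisms $\Phi_x:E^u_x\to W(x)$. They depend continuously on $x$ in the $C^\infty$ topology, they satisfy $g_t\circ\Phi_x=\Phi_{g_tx}\circ D_t$, and $\Phi_{x'}^{-1}\circ\Phi_x$ is affine for $x'\in W(x)$.

\smallskip
The bounds in (F1) come from the invariant section theorem, and the limit in (F2) converges at the rate $e^{(b-2)t}$ with all derivatives. So the bounds are locally uniform in the metric, and $U^\pm$ and $\Phi_x$ depend continuously on it. For a geometric study of this flat structure see \cite{BCH}.

We write $x+z$ for $\Phi_x(z)$, and we move vectors and covectors along a leaf by affine parallelism. Fix $r_0<1/200$ such that the norms at $x$ and at $x+z$ agree within a factor $1.01$ whenever $\abs z\leq100r_0$.

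\begin{notn}
For $\theta,w\in(E^u_x)^*$, let $q_t(z)$ be the inner product of the covectors $\theta\circ D_{-t}$ and $w\circ D_{-t}$ at $g_t(x+z)$. Put $G=(U^++U^-)^{-1}$. If $A(t)$ is the unstable Jacobi tensor with $A(0)=\mathrm{Id}$, then $A(t)\int_t^\infty(A^*A)^{-1}$ is a stable one. Differentiating it at $t=0$ gives
\[
\langle G(x+z)\theta,w\rangle=\int_0^\infty q_t(z)\,dt .
\]
For $t<0$ let $\tilde q_t$ be $q_t$ minus its cubic Taylor polynomial at $z=0$. By \eqref{eq:rates}, $\tilde q_t$ and all its derivatives are $O(e^{-(4-2b)\abs t}\abs\theta\abs w)$ on bounded sets. Define
\begin{equation}\label{eq:Theta}
\Theta_x(z)(\theta,w)=\langle G(x+z)\theta,w\rangle+\int_{-\infty}^0\tilde q_t(z)\,dt .
\end{equation}
The last term is smooth in $z$. Moving the base point $x$ within its leaf changes $\Theta$ by a cubic polynomial. We write $\Theta_x(z)w$ for the vector $\theta\mapsto\Theta_x(z)(\theta,w)$.
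\end{notn}

\begin{notn}
Let $x,x_1\in X$ be close, and take nearby lifts to the universal cover. The holonomy $h_{x_1,x}$ sends a point of $W(x_1)$ to the point of $W(x)$ with the same forward endpoint. Let $w=w(x,x_1)\in E^s_x=(E^u_x)^*$ be the affine coordinate of the point where the stable leaf of $x$ meets the weak unstable leaf of $x_1$. Both $h$ and $w$ are equivariant under the flow.

Let $Y_k$ be the bundle of $k$-dimensional subspaces of $E^u$. For $y=(x,E)\in Y_k$ we call $x+E$ the \emph{plane of $y$}. Let $N_y=E^u_x/E$, with the quotient norm $\norm\cdot_y$, and let $\pi_y:W(x)\to N_y$ be the projection. For $y_1=(x_1,E_1)$ near $y$ we put
\[
\Sigma(y,y_1)=h_{x_1,x}(x_1+E_1)\subset W(x).
\]
Over $\{z\in E:\abs z\leq1/2\}$ this is locally the graph of a $C^1$-small map $f_{y,y_1}$ with values in $E^\perp\cong N_y$.
\end{notn}

\begin{prop}[Basic Lemma]\label{prop:basic}
There are $\beta>0$ and an integer $r\geq3$, depending only on $\bar b$, such that the following hold uniformly as $\dist(y,y_1)\to0$.
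\begin{enumerate}
\item[a)] On the unit ball, $Dh_{x_1,x}$ and $Dh_{x,x_1}$ are constant up to $O(\abs w^\beta)$.
\item[b)] For some polynomial map $P:E\to N_y$ of degree at most $r$,
\begin{equation}\label{eq:expansion}
f_{y,y_1}(z)=P(z)+\Theta_x(z)w+o(\abs w)\mod E .
\end{equation}
\end{enumerate}
\end{prop}

\begin{proof}
Put $h=h_{x_1,x}$. If $w=0$ then $h$ is affine, so let $w\neq0$. We work in the smooth manifold of oriented geodesics of the universal cover.

First, the derivative $E^s_x\to E^s_{x'}$ of the unstable holonomy is the parallel transport of covectors. Indeed both maps are equivariant, and both are $\mathrm{Id}+O(\dist(x,x'))$. Comparing them at time $-t$ shows that they differ by $O(e^{(b-2)t})$ for every $t>0$.

Choose a uniformly smooth tubular neighbourhood of a ball in $W(x)$ whose fibres are tangent to the spaces $\{J(0)=0\}$. Let $h^0:W(x_1)\to W(x)$ be the projection along its fibres. All derivatives of $h^0$ are uniformly bounded. By (F1) and the previous paragraph, $x_1+z$ is displaced from $x+h(z)$ by the stable vector $w+O(\abs w^{1+\alpha})$. The stable Jacobi field corresponding to $w$ has $J(0)=-Gw$. Therefore
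\begin{equation}\label{eq:h0}
h(z)=h^0(z)+G(x+h(z))w+O(\abs w^{1+\alpha}).
\end{equation}

We apply \eqref{eq:h0} to $g_{-t}x$ and $g_{-t}x_1$, where $t=\frac\alpha{10}\log(1/\abs w)$, and conjugate by $D_t$. The error term becomes $O(e^{6t}\abs w^{1+\alpha})=o(\abs w)$. The $m$-th derivative of the first term becomes $O(e^{(b-m)t})$ for $m\geq1$. Hence that term equals $P_0(z)+o(\abs w)$, for a polynomial $P_0$ whose degree is bounded in terms of $\alpha$. The second term becomes
\[
\Theta_x(h(z))w+C(h(z))w+o(\abs w),
\]
where $C$ is a cubic polynomial with coefficients $O(e^{4t})$. In particular $h=P_0+O(e^{4t}\abs w)$, so we may replace $C(h(z))w$ by $C(P_0(z))w$. Since $h$ tends to the identity, we may also replace $\Theta_x(h(z))w$ by $\Theta_x(z)w$. Finally, $P_0$ is affine up to $O(e^{(b-2)t})$. Thus for some $\beta>0$,
\begin{equation}\label{eq:h1}
h(z)=L(z)+P_1(z)+\Theta_x(z)w+o(\abs w),
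\end{equation}
where $L$ is affine and close to the identity, and $P_1$ is a polynomial of bounded degree with coefficients $O(\abs w^\beta)$. Interpolating with the $C^{1+\alpha}$ bound on $h$, and decreasing $\beta$, we get a).

Parametrize the plane of $y_1$ by the $E$-component $u$ of $L$, and regard $L$ and $P_1$ as functions of $u$. The $E$-component of $h$ is then $z=u+P_1^E(u)+O(\abs w)$. Starting from $u=z$ and iterating $u\mapsto z-P_1^E(u)$ exactly $\lceil1/\beta\rceil$ times, we express $u$ as a polynomial in $z$ up to $O(\abs w)$. The $E^\perp$-component of $L+P_1$ has Lipschitz constant $o(1)$ in $u$. So substitution into \eqref{eq:h1} gives b).
\end{proof}

\begin{defn}\label{def:rough}
Let $C_*\geq1$ and $(x,E)\in Y_k$. A probability measure $\nu$ on $\{z\in E:\abs z\leq r_0\}$ is \emph{admissible} if it gives mass at most $C_*\varrho^{k-1/3}$ to every open ball of radius $\varrho r_0$. The metric is \emph{$C_*$-rough} if there is $c>0$ such that
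\begin{equation}\label{eq:rough}
\int\abs{P(z)+\Theta_x(z)(\theta,w)}\,d\nu(z)\geq c\,(\norm P+\abs\theta\abs w)
\end{equation}
for all $1\leq k<d$, all $(x,E)\in Y_k$, all admissible $\nu$, all covectors $\theta,w$, and all real polynomials $P$ on $E$ of degree at most $r$. Here $\norm P$ is the supremum on the unit ball.
\end{defn}

Normalized Lebesgue measure is admissible. For the rest of this section we assume that the metric is $C_*$-rough, that $1\leq k<d$, and that $\epsilon<\beta$.

\begin{notn}
We measure the divergence of two nearby planes at scale $t\geq0$ by
\[
\Delta_t(y,y_1)=\sup\{\norm{\pi_y(x+z)}_y:\ x+z\in\Sigma(y,y_1),\ \abs{D_{-t}z}\leq2r_0\}.
\]
This is nondecreasing in $t$. When $g_{-t}y_1$ is near $g_{-t}y$, we put
\[
f^t_{y,y_1}=D_t\circ f_{g_{-t}y,\,g_{-t}y_1}:\{z\in D_{-t}E:\abs z\leq10r_0\}\to N_y .
\]
\end{notn}

\begin{prop}\label{prop:pairs}
There are $m_0\geq1$, depending only on $d$ and $\bar b$, and $C_0\geq1$ with the following property. Fix $L>0$. Consider sequences with $\dist(y,y_1)\to0$, $j\to\infty$ and $\Delta_j(y,y_1)\leq1$. Let $i\in[j,j+L]$ and $f=f^i_{y,y_1}$.
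\begin{enumerate}
\item[a)] $\dist(g_{-t}y,g_{-t}y_1)\to0$ uniformly for $0\leq t\leq j+L$.
\item[b)] Up to a uniform error $o(1)$, the maps $f$ are equicontinuous, and $f$ lies in a vector space of dimension at most $m_0$ determined by $y$ and $i$. Eventually, for every admissible $\nu$,
\begin{equation}\label{eq:remez}
\Delta_i\leq\sup\norm f_y\leq C_0\int\norm f_y\,d\nu\leq C_0\Delta_i,
\qquad\Delta_i\leq C_0e^{m_0L}\Delta_j .
\end{equation}
\item[c)] Suppose that $\abs{D_{-i}z}\leq5r_0$ and that $\norm{\pi_y(x+z)}_y$ is bounded. Let $\bar z$ be the orthogonal projection of $D_{-i}z$ to $D_{-i}E$. Then
\begin{equation}\label{eq:star}
\pi_{y_1}\bigl(h_{x,x_1}(x+z)\bigr)=\pi_y(x+z)-f(\bar z)+o(1).
\end{equation}
Moreover, there are linear maps $\cA:N_y\to N_{y_1}$ tending to the identity such that $D_{-i}\cA D_i$ is asymptotically isometric.
\end{enumerate}
\end{prop}

\begin{proof}
Fix $\delta_1>0$ so small that the error in \eqref{eq:expansion} is at most $c\abs w/2$ for pairs at distance at most $\delta_1$. Suppose that $g_{-t}y$, $g_{-t}y_1$ is such a pair, with data $P_t$ and $w_t$. For a unit covector $\theta$ on $N_y$ put $\theta_t=\theta\circ D_t$, and let
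\[
\Lambda_t=\sup\nolimits_\theta\,(\norm{\theta_tP_t}+\abs{\theta_t}\abs{w_t}).
\]
Apply \eqref{eq:expansion} and \eqref{eq:rough} to each $\theta_t$. This shows that $\Lambda_t$, $\Delta_t$, $\sup\norm{f^t}_y$ and $\int\norm{f^t}_y\,d\nu$ are all comparable.

If also $t\leq j$, then $\Lambda_t=O(1)$. Since $\abs{\theta_t}\geq e^t$, both $w_t$ and $f_{g_{-t}y,g_{-t}y_1}$ are $O(e^{-t})$. The bound on $w_t$ gives $\dist(g_{-t}x,g_{-t}x_1)=O(e^{-t}+\dist(y,y_1))$. The bound on $f$ then shows that the angle between the two subspaces at time $-t$ tends to $0$ if $t\to\infty$. For bounded $t$ the same is true by continuity. Hence the distance cannot reach $\delta_1$ for the first time at any $t\leq j$, and a) follows.

By \eqref{eq:rates}, $\abs{\theta_i}\abs{w_i}\leq e^{4L}\Lambda_j$. On the ball of radius $r_0e^{-2L}$ we have $\norm f_y\leq\Delta_j$, so there $\theta_iP_i=O(e^{4L}\Delta_j)$. Since $\deg P_i\leq r$, we obtain $\Lambda_i=O(e^{(2r+4)L}\Delta_j)$, with a constant independent of $L$. Together with \eqref{eq:expansion} this proves b). It also gives $\abs{w_i}=O(e^{-i})$.

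For c), consider the derivative of the holonomy at $g_{-i}x$. Restrict it to the orthogonal complement of $D_{-i}E$, and project modulo $D_{-i}E_1$. By a) this map is asymptotically isometric. Let $\cA$ be its conjugate by $D_i$.

The point of the graph over $\bar z$ is sent into the plane of $g_{-i}y_1$, and it differs from $D_{-i}z$ by a vector orthogonal to $D_{-i}E$. The condition number of $D_i$ on a normal space is at most $e^{\epsilon i}$; for $d=2$ this is because the normal space is a line. So with $\xi=\pi_y(x+z)-f(\bar z)$, Proposition~\ref{prop:basic}a) gives
\[
\pi_{y_1}\bigl(h_{x,x_1}(x+z)\bigr)=\cA\xi+O\bigl(e^{(\epsilon-\beta)i}\norm{\cA\xi}_{y_1}\bigr).
\]
For $\abs z\leq1$ the left side is $\pi_y(x+z)+o(1)$. Also $\bar z\to0$, so $\xi=\pi_y(x+z)-f(0)+o(1)$. It follows first that $\cA$ is bounded, and then that $\cA$ tends to the identity. This proves c).
\end{proof}

\begin{cor}\label{cor:cocycle}
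If both $(y,y_1)$ and $(y,y_2)$ are as in Proposition~\ref{prop:pairs}, then
\[
\sup_{\abs z\leq r_0}\norm{f^i_{y,y_2}-f^i_{y,y_1}}_y-o(1)\leq\Delta_i(y_1,y_2)\leq\sup\norm{f^i_{y,y_2}-f^i_{y,y_1}}_y+o(1).
\]
\end{cor}

\begin{proof}
We have $\Sigma(y_1,y_2)=h_{x,x_1}\Sigma(y,y_2)$. Apply \eqref{eq:star} to the points of $\Sigma(y,y_2)$.
\end{proof}

\section{Limiting measures and invariance under the horocycle flow}

\begin{prop}\label{prop:straight}
Let $\psi$ range over a $C^2$-bounded family of curves on which $\abs v$ is bounded away from $0$. Put $\xi_t(s,\varrho)=(g_t\psi(s),\varrho D_tv(s))\in E^u$. Then for every $R>0$,
\[
\dist\bigl(\xi_t(s+u\varrho,\varrho),\ \phi_u\xi_t(s,\varrho)\bigr)\xrightarrow{t\to\infty}0,
\]
uniformly for $\abs u\leq R$, $\abs{\varrho D_tv(s)}\leq R$ and $s,s+u\varrho\in I$.
\end{prop}

\begin{proof}
Note that $\varrho=O(e^{-t})$. Let $z_j$ be the position of $g_j\psi(s+u\varrho)$ in exponential coordinates of $X$ at $g_j\psi(s)$. Then $z_0=u\varrho\psi'(s)+O(e^{-2t})$ and $z_{j+1}=Dg_1z_j+O(\abs{z_j}^2)$. The linear term $u\varrho Dg_j\psi'(s)$ is $O(e^{j-t})$. Since $b<2$, induction on $j$ gives
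\[
z_j-u\varrho Dg_j\psi'(s)=O\Bigl(\sum_{i\leq j}e^{b(j-i)}e^{2(i-t)}\Bigr)=O(e^{2(j-t)}),
\]
as long as $T=t-j$ exceeds a constant. The weak stable component of the linear term is $O(e^{-t})$. Applying $g_T$, we find that $g_t\psi(s+u\varrho)$ is within $O(e^{(b-2)T}+e^{bT-t})$ of $g_t\psi(s)+u\varrho D_tv(s)$. Let $t\to\infty$ and then $T\to\infty$. This proves the assertion for the base points.

Now apply this assertion at $s+u\varrho$ in place of $s$. The vector $\varrho D_tv(s+u\varrho)$ stays bounded, for otherwise the curve would move a definite distance over a parameter interval of length $o(\varrho)$. So we have two affinely parametrized segments approximating the same parametrized curve, and their velocities are asymptotic.
\end{proof}

\begin{theo}\label{thm:invariant}
Let $\psi_j$ belong to such a family, with unstable components $v_j$, and let $t_j\to\infty$. Let $\lambda_j$ be the image of normalized Lebesgue measure on $I$ under $s\mapsto(g_{t_j}\psi_j(s),\R D_{t_j}v_j(s))\in Y_1$. Then every weak-$*$ limit of $\{\lambda_j\}$ is horocycle invariant.
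\end{theo}

\begin{proof}
The lift of $\lambda_j$ to $E^u\smallsetminus0$ is the image of $\abs I^{-1}ds\,d\varrho/\abs\varrho$ under $\xi_{t_j}$. The map $(s,\varrho)\mapsto(s+u\varrho,\varrho)$ preserves this measure, apart from an effect at the ends of $I$. For a compactly supported test function only $\varrho=O(e^{-t_j})$ occurs, so this effect tends to $0$. Now use Proposition~\ref{prop:straight}.
\end{proof}

\section{Divergence of planes and additional invariance}

The space $Y_k$ is laminated by the affine leaves $\{(x+z,E):z\in E^u_x\}$. A finite measure $\lambda$ on $Y_k$ has leafwise measures $\lambda_y$ on $E^u_x$, defined up to scalars; see \cite[\S6]{EL}. On a conull set, $0$ lies in the support of $\lambda_y$, and the measures at two points of one leaf are translates of each other. We call $\lambda$ \emph{$k$-invariant} if $\lambda_{(x,E)}$ is invariant under translation by $E$ almost everywhere. This property is preserved by $g_t$. For $k=1$ it is the same as horocycle invariance.

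\begin{theo}\label{thm:extra}
There is $b_n\in(1,2]$, with $b_3=2$, and for each $b<b_n$ there is $C_*=C_*(n,b)$, such that the following holds. Suppose that the metric is $C_*$-rough, that $1\leq k<d$, and that $\lambda$ is a $k$-invariant probability measure. Then for a.e.\ $y=(x,E)$, the measure $\lambda_y$ is invariant under a subspace strictly containing $E$.
\end{theo}

The proof occupies this section. The largest subspace preserving $\lambda_y$ is constant along leaves. So if the theorem fails, we may restrict $\lambda$ and assume that this subspace is $E$ almost everywhere. We require of $b_n$ that
\begin{equation}\label{eq:pinch}
\epsilon<\beta,\qquad d\epsilon\leq1/12,
\end{equation}
and we shall impose one more upper bound on $\epsilon$ in \S\ref{sub:good}. For $d=2$ these conditions are void. For $d\geq3$ they force $\bar b=3/2$, so $\beta$ and $m_0$ depend only on $d$.

\subsection{Leafwise measures}\label{sub:leaf}

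We shall use the mass transport principle. Let $F(y,y';\nu)\geq0$ be a measurable function of two points of a leaf and a measure $\nu$ on that leaf, homogeneous of degree $-1$ in $\nu$. Then
\begin{equation}\label{eq:mtp}
\iint F(y,y';\lambda_y)\,d\lambda_y(y')\,d\lambda(y)=\iint F(y',y;\lambda_y)\,d\lambda_y(y')\,d\lambda(y).
\end{equation}
For pairs in one plaque of a lamination box this is Fubini's theorem, and countably many boxes cover all pairs. The same identity holds for the lamination by planes, whose leafwise measures are Lebesgue measures.

Let $\hat B_j=\{z:\abs{D_{-j}z}\leq r_0\}$. In a leaf, the set of $y$ for which a given point lies in $y+\hat B_j$ can be split into $O(e^{2dj})$ sets of diameter $r_0/2$. So \eqref{eq:mtp} gives
\[
\int\lambda_y(\hat B_j)/\lambda_y(\hat B_0)\,d\lambda(y)=O(e^{2dj}).
\]
If some translation multiplied $\lambda_y$ by a scalar different from $1$, the integrand would grow like $\exp(ce^j)$. By Fatou's lemma this happens only on a null set.

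Let $\bar\lambda_y$ be the measure induced by $\lambda_y$ on $N_y$. By the above, the closed group of translations preserving $\bar\lambda_y$ up to scalars is discrete. By Lusin's theorem there are a compact set $\cK$ of measure as close to $1$ as we wish, contained in the conull set mentioned above, and a number $\rho\in(0,r_0/10)$, such that:

\smallskip
(K1) suitably normalized, $\bar\lambda_y$ depends continuously on $y\in\cK$;

(K2) if $y\in\cK$ and $0<\norm p_y\leq\rho$, then the translate of $\bar\lambda_y$ by $p$ is not proportional to $\bar\lambda_y$.

\subsection{Returns of the normal metric}

The normal spaces at the points $y'$ of the plane of $y$ are all identified with $N_y$, but the norms $\norm\cdot_{y'}$ vary. Let $\abs\cdot$ be a Lebesgue measure on this plane. Define
\begin{align*}
B_j(y)&=\{y+z:z\in E,\ \abs{D_{-j}z}\leq r_0\},\\
A_j(y)&=\{y'\in B_j(y):\tfrac12\norm\cdot_y\leq\norm\cdot_{y'}\leq2\norm\cdot_y\},\\
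A_j^+(y)&=\{y'\in4B_j(y):\tfrac18\norm\cdot_y\leq\norm\cdot_{y'}\leq8\norm\cdot_y\},
\end{align*}
where ellipsoids are dilated about their centres. Put $a_j=\abs{A_j}/\abs{B_j}$ and $a_j^+=\abs{A_j^+}/\abs{B_j}$. Then $a_0=1$ and $0<a_j\leq1$.

\begin{prop}\label{prop:transport}
There is $Q$, depending only on $d$, such that for every Borel set $\Omega\subset Y_k$ and all $0\leq i\leq j$,
\begin{gather}
\int\frac{\abs{A_j^+(y)\cap\Omega}}{\abs{A_j(y)}}\,d\lambda(y)\leq Q\lambda(\Omega),\label{eq:T1}\\
\int\frac{d\lambda}{a_j}\leq Q(1+j)e^{2d^2\epsilon j},\qquad\int\frac{a_j}{a_i}\,d\lambda\leq Q.\label{eq:T2}
\end{gather}
\end{prop}

\begin{proof}
Call a subset $S$ of a plane a \emph{$j$-cell} if $g_{-j}S$ has diameter at most $r_0/2$ and the normal norms at any two of its points agree within a factor $2$. Then $S\subset A_j(y)$ for every $y\in S$, and hence $\int_S\abs{A_j(y)}^{-1}dy\leq1$. All implied constants below depend only on $d$.

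For fixed $y'$, the set $\{y:y'\in A_j^+(y)\}$ is a union of $O(1)$ $j$-cells. So \eqref{eq:mtp} gives \eqref{eq:T1}.

On the set $\{y:y'\in B_j(y)\}$ the normal norms lie between $e^j/2$ and $2e^{bj}$ times a fixed Euclidean norm. If $d=2$, this set is therefore a union of $O(1+j)$ $j$-cells. If $d\geq3$, we rescale the Gram matrices so that they are at least $\mathrm{Id}$, and record their entries up to $1/d$. This gives $O(e^{2d^2\epsilon j})$ $j$-cells. The first part of \eqref{eq:T2} follows.

For the second part we apply \eqref{eq:mtp} to
\[
F(y,y')=1_{A_j(y)}(y')\,\frac{\abs{B_i(y)}}{\abs{B_j(y)}\,\abs{A_i(y)}} .
\]
For fixed $y'$, choose a maximal family of points $y_m$ with $y'\in A_j(y_m)$ which are $r_0/4$-separated at time $-i$. The ellipsoids $\frac1{10}B_i(y_m)$ are disjoint and lie in $2B_j(y')$. The relevant points $y$ near $y_m$ form $O(1)$ $i$-cells. Hence $\int F(y,y')\,dy=O(\sum_m\abs{B_i(y_m)}/\abs{B_j(y')})=O(1)$.
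\end{proof}

Let $l$ be a positive integer and $C_1\geq1$, both to be chosen. A \emph{scale} is a nonnegative multiple of $l$. We call a scale $j$ \emph{regular} for $y$ if
\[
a_i^+(y)\leq C_1e^{(j-i)/4}a_j(y)\quad\text{for all scales }i\leq j .
\]

\begin{prop}\label{prop:regular}
{\rm a)} The $\lambda$-average of the proportion of irregular scales in $[0,J]$ is at most $16d^2\epsilon+8Q/l+10Q/C_1+o(1)$ as $J\to\infty$.

{\rm b)} There is $C_*=C_*(d,l,C_1)$ with the following property. Let $Z\subset A_j(y)$ with $\abs Z\geq\abs{A_j(y)}/2$, and suppose that $j$ is regular for $y$ and for every point of $Z$. Then the image under $D_{-j}$ of normalized Lebesgue measure on $Z$ is admissible.
\end{prop}

\begin{proof}
a) Let $J$ be a scale. Put $u_j=-\log a_j$ and $S=\sum(u_j-u_{j-l})^+$, where the sum is over the scales $0<j\leq J$. Then $S\leq u_J+\sum a_j/a_{j-l}$. By \eqref{eq:T2} and Jensen's inequality,
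\[
\int S\,d\lambda\leq(2d^2\epsilon+Q/l+o(1))J .
\]
Consider the scales $j$ such that $u_j-u_i>(j-i)/8$ for some scale $i<j$. Starting from the right, we cover them by disjoint intervals $(i,j]$ of this kind. Their number is therefore at most $8S/l$. On the other hand $\int a_i^+/a_i\,d\lambda\leq Q$ by \eqref{eq:T1}. So for fixed $j$, the set where $a_i^+>C_1e^{(j-i)/8}a_i$ for some $i\leq j$ has measure at most $10Q/C_1$. A scale with neither defect is regular.

b) Let $y'\in Z$. Then $Z\cap B_i(y')\subset A_i^+(y')$ and $A_j(y')\subset A_j^+(y)$. Regularity at $y'$ and at $y$ gives
\begin{equation}\label{eq:frost}
\frac{\abs{Z\cap B_i(y')}}{\abs Z}=O\Bigl(e^{(j-i)/4}\frac{\abs{B_i(y')}}{\abs{B_j(y)}}\Bigr).
\end{equation}
We now view all sets at time $-j$. The semi-axes of $B_i(y')$ then lie between $\frac12r_0e^{-b(j-i)}$ and $2r_0e^{-(j-i)}$. Take a ball of radius $\varrho r_0\leq r_0/4$ containing $y'$, and let $i$ be the least scale such that $B_i(y')$ contains this ball. Then $\varrho=O(e^{-(j-i)})$.

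If $i>0$, the shortest semi-axis of $B_i(y')$ is $O(\varrho r_0)$. Since $(k-1)(b-1)\leq d\epsilon$, \eqref{eq:frost} bounds the mass of the ball by $O(\varrho^ke^{(1/4+d\epsilon)(j-i)})$. This is $O(\varrho^{k-1/3})$ by \eqref{eq:pinch}. If $i=0$, we use $1\leq C_1e^{j/4}a_j(y)$ to bound the mass by $O(\varrho^ke^{j/4})=O(\varrho^{k-1/4})$.
\end{proof}

\subsection{Planes do not separate at good scales}\label{sub:good}

Let $\eta>0$ be a small constant depending only on $d$, specified in the next proof. We call a scale $j$ \emph{good} for $y$ if:
\begin{enumerate}
\item[i)] it is regular for $y$;
\item[ii)] it is regular for at least $3/4$ of the points of $A_j(y)$, in measure;
\item[iii)] $\abs{A_j^+(y)\smallsetminus\cK}\leq\eta\abs{A_j(y)}$.
\end{enumerate}
Put $\sigma=1/(10m_0^2)$. We choose $l$, $C_1$ and the last upper bound on $\epsilon$ so that
\[
(1+4Q)(16d^2\epsilon+8Q/l+10Q/C_1)<\sigma/2 .
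\]
This fixes $b_n$ and $C_*$, independently of the metric. We take $\cK$ with $\lambda(Y_k\smallsetminus\cK)<\eta\sigma/(2Q)$. By \eqref{eq:T1} and Proposition~\ref{prop:regular}a), for large $J$,
\begin{equation}\label{eq:mostgood}
\text{the average proportion of scales in $[0,J]$ which are not good is $<\sigma$.}
\end{equation}

\begin{prop}\label{prop:nosep}
Let $L>0$ and $\rho_1=\rho/(4C_0^2e^{m_0L})$. There are $\delta_0>0$ and $j_0$ with the following property. Let $y,y_1\in\cK$ with $\dist(y,y_1)<\delta_0$, let $j\geq j_0$, and suppose that some scale $i\in[j,j+L]$ is good for both points. Then
\[
\Delta_j(y,y_1)\leq\rho_1\ \Longrightarrow\ \Delta_{j+L}(y,y_1)\leq\rho_1 .
\]
\end{prop}

\begin{proof}
Otherwise there is a sequence of counterexamples with $\dist(y,y_1)\to0$ and $j\to\infty$. Use \eqref{eq:remez}, and Corollary~\ref{cor:cocycle} with $y_2=y$. They show that $\Delta_i(y,y_1)$ and $\Delta_i(y_1,y)$ are both bounded away from $0$ and eventually at most $\rho/3$. From here on we use only this symmetric information. So we may assume that $a_i(y_1)\leq a_i(y)$. Put $f=f^i_{y,y_1}$ and $h=h_{x,x_1}$, and regard $f$ as a function on $B_i(y)$.

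\emph{Step 1: the local picture.} Let $y'=(x',E)\in A_i(y)$. By Proposition~\ref{prop:pairs}a), the points $x'$ and $h(x')$ are $o(1)$-close at time $-i$. They lie on one local weak stable leaf, so they are still $o(1)$-close at time $0$. Hence $h$ tends to the identity in the affine charts at $x'$ and $h(x')$.

By \eqref{eq:star} and the equicontinuity of $f$, the linear projections
\begin{equation}\label{eq:proj}
E^u_{x'}\to N_y\quad\text{and}\quad E^u_{h(x')}\to N_{y_1}
\end{equation}
differ by $o(1)$, and
\begin{equation}\label{eq:disp}
\pi_{y_1}(h(x'))=-f(y')+o(1).
\end{equation}
The nonzero singular values of the first map in \eqref{eq:proj} lie in $[1/2,2]$. So the plane of $y_1$ passes within $\rho$ of $h(x')$. It meets the ball of radius $r_0$ about $h(x')$ in a disc $V(y')$ of radius at least $r_0/2$, and $V(y')\subset A_i^+(y_1)$.

\emph{Step 2: most of these discs meet $\cK$.} We claim that
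\begin{equation}\label{eq:vol}
\abs{V(y')}/\abs{B_i(y_1)}\asymp\abs{B_0(y')}/\abs{B_i(y)},
\end{equation}
with constants depending only on $d$. The two sides are comparable to the Jacobians of $D_{-i}$ on $E_1$ at $h(x')$ and on $E$ at $x'$. Each of these is the Jacobian on $E^u$ divided by the Jacobian on the normal space. The Jacobians on $E^u$ are comparable because $Dh$ is almost isometric both at time $0$ and at time $-i$. The normal Jacobians are comparable by \eqref{eq:proj} and the last assertion of Proposition~\ref{prop:pairs}c). This proves \eqref{eq:vol}.

Let $Z_0$ be the set of $y'\in A_i(y)$ such that $V(y')\cap\cK=\emptyset$. Take a maximal subset of $Z_0$ which is $10r_0$-separated in the leaf. Its discs are disjoint and lie in $A_i^+(y_1)\smallsetminus\cK$. By \eqref{eq:vol} there is $C=C(d)$ such that
\[
\frac{\abs{Z_0}}{\abs{B_i(y)}}\leq C\,\frac{\abs{A_i^+(y_1)\smallsetminus\cK}}{\abs{B_i(y_1)}}\leq C\eta\,a_i(y_1)\leq C\eta\,a_i(y).
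\]
We set $\eta=1/(4+4C)$. Let $Z$ be the set of points of $(A_i(y)\cap\cK)\smallsetminus Z_0$ for which $i$ is regular. Then $\abs Z\geq\abs{A_i(y)}/2$. By Proposition~\ref{prop:regular}b) and \eqref{eq:remez}, there is $y'\in Z$ with
\[
\Delta_i(y,y_1)/C_0\leq\norm{f(y')}_y\leq\rho/3 .
\]
Choose $y_1'\in V(y')\cap\cK$.

\emph{Step 3: passage to the limit.} Along a subsequence, $y$ and $y_1$ tend to a point $y_*$, while $y'\to y'_*$ and $y_1'\to y''_*$. All three limits lie in $\cK$. We may also assume that the maps \eqref{eq:proj} converge, and so induce an isomorphism $\Pi:N_{y'_*}\to N_{y_*}$. By Step~1, $y''_*=y'_*+z$ lies on the leaf of $y'_*$. By \eqref{eq:disp}, the class $p$ of $z$ in $N_{y'_*}$ satisfies $\Pi p=\lim f(y')$. Thus $0<\norm p_{y'_*}\leq\rho$.

Since $y'$ lies on the plane of $y$, the first map in \eqref{eq:proj} carries $\bar\lambda_{y'}$ to a multiple of $\bar\lambda_y$. In the same way the second carries $\bar\lambda_{y_1'}$ to a multiple of $\bar\lambda_{y_1}$. By (K1), both $\bar\lambda_{y'_*}$ and $\bar\lambda_{y''_*}$ are multiples of $\Pi^{-1}\bar\lambda_{y_*}$. But up to a scalar they differ by the translation $p$. This contradicts (K2).
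\end{proof}

\subsection{Counting}

Choose a multiple $L$ of $l$ so large that
\begin{equation}\label{eq:L}
2\,(20C_0^2e^{m_0L})^{4\sigma m_0}\leq e^{L/2}.
\end{equation}
This is possible because $4\sigma m_0^2=2/5$. Let $\rho_1$, $\delta_0$ and $j_0$ be as in Proposition~\ref{prop:nosep}. We decrease $\delta_0$, and increase $j_0$ to a multiple of $L$, so that the errors $o(1)$ in Proposition~\ref{prop:pairs} and Corollary~\ref{cor:cocycle} are below $\rho_1/10$.

Let $J$ be a large multiple of $L$, and divide $[0,J)$ into blocks $[j,j+L)$. Call a block good for $y$ if more than half of its scales are good for $y$. By \eqref{eq:mostgood}, there is $\cK_J\subset\cK$ with $\lambda(\cK_J)\geq1/4$, each of whose points has at most $4\sigma J/L$ blocks which are not good.

Partition $\cK_J$ into sets within which $\dist<\delta_0$ and $\Delta_{j_0}\leq\rho_1$ for all pairs. Their number is bounded independently of $J$. Refine this partition according to the list of good blocks, which multiplies the number of sets by at most $2^{J/L}$. We now refine block by block, starting at $j=j_0$. Suppose that $\Delta_j\leq\rho_1$ for all pairs in a set $S$ of the current partition.

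If $[j,j+L)$ is good on $S$, then any two points of $S$ have a common good scale in this block. By Proposition~\ref{prop:nosep}, $\Delta_{j+L}\leq\rho_1$ on $S\times S$, and we leave $S$ undivided.

Otherwise fix $y\in S$. By Proposition~\ref{prop:pairs}b), the maps $f^{j+L}_{y,y_1}$ for $y_1\in S$ lie within $\rho_1/10$ of a ball of radius $2C_0^2e^{m_0L}\rho_1$ in a normed space of dimension at most $m_0$. Cover that ball by at most $(20C_0^2e^{m_0L})^{m_0}$ sets of diameter $\rho_1/2$, and divide $S$ accordingly. By Corollary~\ref{cor:cocycle}, $\Delta_{j+L}\leq\rho_1$ for all pairs in each part.

By \eqref{eq:L}, we end with $O(e^{J/2})$ sets $S$ on which $\Delta_J\leq\rho_1$. By Proposition~\ref{prop:pairs}a), $g_{-t}S$ has small diameter for all $0\leq t\leq J$. So $g_{-J}S$ lies in a lamination box of fixed size, and by \eqref{eq:rates} it meets each plaque in a set of diameter $O(e^{-J})$. The probability measure $(g_{-J})_*\lambda$ is $k$-invariant. Hence $\lambda(S)=O(e^{-kJ})$, and $\lambda(\cK_J)=O(e^{-J/2})$. This is false for large $J$, and Theorem~\ref{thm:extra} is proved. \qed

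\section{Roughness of generic metrics}

Let $\cO$ be a small open set of metrics, on which $-b^2<K<-1$ and one value of $r_0$ serves.

\begin{theo}\label{thm:generic}
For every $C_*$, the $C_*$-rough metrics are open and dense in $\cO$.
\end{theo}

\subsection{Reduction to a single scale}

For $B\geq1$ let $\cF_B$ be the family of functions
\[
F(s)=P(s)+\Theta_x(sv)(\theta,w),\quad\abs s\leq1,
\]
where $v,\theta,w$ have norm $1$, $\deg P\leq r$ and $\norm P\leq B$. This family is compact, depends continuously on the metric, and is bounded in $C^{1+2\alpha}$.

For $\ell>0$ put $\zeta=\ell^{16/\alpha}$ and $\omega=\zeta^{1+\alpha}$. We call a metric \emph{$(B,\ell)$-exceptional} if some $F\in\cF_B$ satisfies $\abs F\leq\omega$ at $\ell^{-1/10}$ or more points of $\zeta\Z$ which are $\ell^2$-separated and lie in an interval of length $3\ell$. This is a closed condition on the metric.

\begin{prop}\label{prop:perturb}
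Let $B\geq1$. For all sufficiently small $\ell$, a given nonempty open subset of $\cO$ contains a metric which is not $(B,\ell)$-exceptional.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:generic}, given Proposition~\ref{prop:perturb}]
In \eqref{eq:rough} we may normalize $\abs\theta=1$ and $\norm P+\abs w=1$. The data, including $\nu$, then range over a compact set, and the integral is continuous in the data and the metric. So roughness is an open condition. It holds as soon as no admissible measure is carried by the zero set of one of these functions. For this it suffices that each zero set have Hausdorff dimension less than $k-1/3$.

By Baire's theorem there is a dense set of metrics which, for every integer $B$, fail to be $(B,\ell)$-exceptional for arbitrarily small $\ell$. Take such a metric and $F\in\cF_B$. At a non-isolated zero of $F$ we have $F'=0$. So at an adjacent point of $\zeta\Z$ we have $\abs F=O(\zeta^{1+2\alpha})$, which is at most $\omega$ for small $\ell$. Hence, for arbitrarily small $\ell$, the non-isolated zeros are covered by $O(\ell^{-11/10})$ intervals of length $4\ell^2$. The zero set of $F$ therefore has dimension at most $11/20$.

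Thus if $w\neq0$, the zero set of $P+\Theta_x(\theta,w)$ in $E$ meets every line in dimension at most $11/20$. By the slicing theorem \cite[Theorem~10.10]{Mat}, a Borel subset of $\R^k$ of dimension greater than $k-1+\gamma$, with $\gamma>0$, meets some line in dimension greater than $\gamma$. So our zero set has dimension at most $k-9/20$. If $w=0$, it is the zero set of a nonzero polynomial, and has dimension at most $k-1$.
\end{proof}

\subsection{Random conformal perturbations}

It remains to prove Proposition~\ref{prop:perturb}. Fix $\bg_0$ in the given open set and a large integer $m$. Define $\delta$ by $\ell=\delta^{m+n}$.

Let $\chi\geq0$ be a smooth radial function supported in the unit ball of $\R^n$, with $\chi(0)>0$. Let $e,e_1,e_2$ be unit vectors with $e_1,e_2\perp e$. The integral of $\partial_{e_1}\partial_{e_2}\bigl(\chi(z)\langle e_1,z\rangle\langle e_2,z\rangle\bigr)$ along the line $\R e$ is at least $\int_{\R e}\chi$. So for one of the functions $\chi(z)z_az_{a'}$, $1\leq a,a'\leq n$, the corresponding integral is bounded away from $0$. This persists for lines passing within a small distance $2c_0$ of the origin.

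Choose a maximal $c_0\delta$-separated subset of $M$. In $\bg_0$-normal coordinates at each of its points, take all the functions $\chi(z/\delta)z_az_{a'}$. Denote the resulting family by $\{\chi_\iota\}$. It has $O(\delta^{-n})$ members, whose supports have bounded overlap. Put
\[
\bg_\tau=\exp\Bigl(2\sum_\iota\tau_\iota\chi_\iota\Bigr)\bg_0,
\]
where the $\tau_\iota$ are independent and uniform in $[-\delta^m,\delta^m]$. Then $\bg_\tau=\bg_0+O(\delta^2)$ in $C^m$. So for large $m$ and small $\delta$, all these metrics lie in the given open set.

By construction, the following holds for each $\bg_\tau$-geodesic $\gamma$, each time $t$ and any parallel unit normal fields $e_1,e_2$. There is $\iota$, with $\chi_\iota$ supported within $2\delta$ of $\gamma(t)$, such that
\begin{equation}\label{eq:bump}
\Bigl|\int_{t-3\delta}^{t+3\delta}\nabla^2\chi_\iota(e_1,e_2)\Bigr|\geq c_1\delta .
\end{equation}
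Here $c_1>0$ is a constant. We shall show that $\bg_\tau$ is exceptional with probability tending to $0$.

\begin{prop}\label{prop:select}
Fix $N$ and $T$, and let $\delta$ be small. For a metric $\bg_\tau$, consider at least $\ell^{-1/10}$ vectors $x+sv$, with $\abs v=1$, whose parameters $s\in[-1,1]$ are $\ell^2$-separated and lie in an interval of length $3\ell$. Then one can choose $N$ of their geodesics $\gamma_1,\dots,\gamma_N$, and times $t_i\in[1,3\log(1/\ell)]$, with the following property. The ball of radius $10\delta$ about $\gamma_i(t_i)$ meets $\bigcup_j\gamma_j[0,t_j+T]$ only in the passage of $\gamma_i$ at time $t_i$.
\end{prop}

\begin{proof}
Let $r_1\leq r_0$ be small compared with the injectivity radius. Start at $t=1$ with all the vectors. Their images under $g_t$ lie on a horocycle segment of length at most $r_1$. Cut this segment into pieces of length $\delta^{1/2}$. If at least $\delta^{-1/200}$ pieces are occupied, stop. Otherwise keep the most occupied piece, increase $t$ by $\frac15\log(1/\delta)$, and repeat. The new segment again has length at most $r_1$, since $b<2$.

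After $11(m+n)$ repetitions, at most one vector could remain, because of the $\ell^2$-separation. Yet at least $\ell^{11/200-1/10}$ would remain. So the process stops earlier. We obtain $t\leq1+\frac{11}5\log(1/\ell)$ and at least $\frac12\delta^{-1/200}$ vectors $y_i=g_t(x+s_iv)$ which are $\delta^{1/2}$-separated in one small unstable plaque. Short orbit segments through them are $\gtrsim\delta^{1/2}$ apart.

Say that $j$ \emph{obstructs} $i$ if $\dist(\pm g_uy_j,y_i)\leq\delta^{2/3}$ for some $u\in[-t-1,T+2]$. We exclude the trivial case of $j=i$, the sign $+$ and $\abs u\leq r_1$. For fixed $j$, a fixed sign and $u$ in a short interval, at most one $i$ can occur. So each $j$ obstructs $O(\log(1/\delta))$ indices.

Also, only $O(\log(1/\delta))$ indices obstruct themselves. To see this, fix the sign, and first let $u$ lie in a short interval below a large negative constant. Two indices $i,i'$ obstructing themselves there would satisfy
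\[
\dist(y_i,y_{i'})=O\bigl(\delta^{2/3}+e^u\dist(y_i,y_{i'})\bigr),
\]
which forces $i=i'$. Now let $u$ be bounded. The sign $-$ is impossible for small $\delta$, by compactness, since no geodesic reverses itself. For the sign $+$, the closing lemma puts $y_i$ within $O(\delta^{2/3})$ of one of finitely many closed orbits. This allows $O(1)$ indices.

We may therefore choose $N$ indices with no obstruction among them. Apart from the main passage, each short segment of a chosen $\gamma_j$ comes within $10\delta$ of $\gamma_i(t')$ only for a set of $t'\in[t,t+r_1/2]$ of diameter $O(\delta^{1/3})$. Otherwise the two segments would be so nearly parallel that $j$ obstructs $i$. The excluded times have total length $O(\delta^{1/3}\log(1/\delta))$, so a suitable $t_i$ exists.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:perturb}]
Let $N$ and then $T$ be large constants, fixed below.

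\emph{Types.} By \eqref{eq:Theta}, a function $F\in\cF_B$ for the metric $\bg_\tau$ has the form
\begin{equation}\label{eq:Psi}
F(s)=\Psi_\tau(\mathbf d(s)),\quad\text{where}\quad
\Psi_\tau(x,U,\theta,w,F_0)=\langle(U+U^-_\tau(x))^{-1}\theta,w\rangle+F_0 .
\end{equation}
The datum $\mathbf d(s)$ consists of $x+sv$, the values of $U^+$, $\theta$ and $w$ at that point, and a number $F_0(s)$. We express it in a fixed finite atlas of $M$.

Fix $q$, depending only on $\alpha$, with $\ell^q\leq\omega$. If $m$ is large, $\mathbf d(s)$ is bounded in $C^q$ uniformly in $\tau$. So on an interval of length $3\ell$ it is within $O(\omega)$ of a polynomial of degree less than $q$ with bounded coefficients. We can take this polynomial from a fixed list of $O(\omega^{-m_1})$ elements, where $m_1$ depends only on $n$ and $q$.

Suppose that $\bg_\tau$ is exceptional, as witnessed by $F$. Proposition~\ref{prop:select} gives $s_1,\dots,s_N\in\zeta\Z$, geodesics $\gamma_i$ and times $t_i$. Let $J_i^1,J_i^2$ be the stable Jacobi fields along $\gamma_i$ with initial values $G\theta$ and $Gw$. At time $t_i$ their lengths are $\gtrsim\ell^6$. Choose $\iota_i$ satisfying \eqref{eq:bump} for their directions at that time. The \emph{type} of $\tau$ consists of the chart, the polynomial, the numbers $s_i$ and the indices $\iota_i$. The number of types is $O(\omega^{-m_1}\zeta^{-N}\delta^{-nN})$.

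\emph{Two parameters of the same type.} Let $\tau,\tau'$ have the same type, and suppose that they differ only in the coordinates $\iota_1,\dots,\iota_N$. Put $\kappa=\max_i\abs{\tau'_{\iota_i}-\tau_{\iota_i}}$. We claim that
\begin{equation}\label{eq:claim}
\kappa=O(\ell^{-13}\omega).
\end{equation}

Write $\bg_{\tau'}=e^{2\varphi}\bg_\tau$. Then $\varphi$ is supported in $N$ balls of radius $2\delta$, and its $j$-th derivatives are $O(\kappa\delta^{2-j})$. View both flows on the bundle of tangent rays. A geodesic spends time $O(\delta)$ in these balls per unit of time. So over a bounded time the two flows differ by $O(\kappa\delta^2)$ in $C^0$ and by $O(\kappa\delta)$ in $C^1$.

Let $e(x)$ be the distance between the two weak stable spaces at $x$. These bundles are uniformly Lipschitz, and they attract under the backward flow. Hence
\[
e(x)\leq Ce^{-t}e(g_tx)+C_t\kappa\delta .
\]
Taking $t$ large and fixed gives $\sup e=O(\kappa\delta)$. If the geodesic of $x$ avoids the balls for time $T$, the two flows agree along it, and so $e(x)=O(e^{-T}\kappa\delta)$ for small $\delta$. These constants do not depend on $T$.

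Let $i$ be an index at which $\kappa$ is attained. The last estimate applies at $\dot\gamma_i(t_i+3\delta)$. From there we integrate the Riccati equation $(U^-)'=(U^-)^2+R$ backwards across the ball, for both metrics. The conformal change alters the curvature operator $R$ by
\[
-\nabla^2\varphi|_{\dot\gamma_i^\perp}-\nabla^2\varphi(\dot\gamma_i,\dot\gamma_i)\,\mathrm{Id}+O(\kappa\delta).
\]
The second term integrates to $0$. So at $\dot\gamma_i(t_i-3\delta)$,
\begin{equation}\label{eq:riccati}
U^-_{\tau'}-U^-_\tau=(\tau'_{\iota_i}-\tau_{\iota_i})\int_{t_i-3\delta}^{t_i+3\delta}\nabla^2\chi_{\iota_i}|_{\dot\gamma_i^\perp}+O\bigl((e^{-T}+\delta)\kappa\delta\bigr).
\end{equation}

The two metrics agree near $\gamma_i[0,t_i-3\delta]$. Let $\mathbf d=\mathbf d(s_i)$ be the datum of $\tau$. Let $\tilde J$ be the $\bg_{\tau'}$-stable Jacobi field with initial value $(U^+_\tau+U^-_{\tau'})^{-1}w$. By \eqref{eq:Psi},
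\[
\Psi_\tau(\mathbf d)-\Psi_{\tau'}(\mathbf d)=\langle(U^-_{\tau'}-U^-_\tau)J_i^1,\tilde J\rangle
\]
at time $0$. The right side is a Wronskian, so we may evaluate it at time $t_i-3\delta$ instead. The initial conditions show that $\tilde J-J_i^2$ is $\bg_\tau$-unstable. Hence the identity $(U^+_\tau+U^-_{\tau'})\tilde J=(U^+_\tau+U^-_\tau)J_i^2$ persists up to time $t_i-3\delta$. At that time, therefore, $\tilde J=J_i^2+O(\kappa\delta\abs{J_i^2})$. If $T$ is large, \eqref{eq:bump} and \eqref{eq:riccati} now give
\[
\abs{\Psi_\tau(\mathbf d)-\Psi_{\tau'}(\mathbf d)}\gtrsim\kappa\delta\ell^{12}.
\]
On the other hand, the datum $\mathbf d'$ of $\tau'$ at $s_i$ is within $O(\omega)$ of $\mathbf d$. Both $\Psi_\tau(\mathbf d)$ and $\Psi_{\tau'}(\mathbf d')$ are at most $\omega$ in absolute value, and $\Psi_{\tau'}$ is uniformly Lipschitz. So the left side is $O(\omega)$. This proves \eqref{eq:claim}.

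\emph{Conclusion.} By \eqref{eq:claim} and Fubini's theorem, each type has probability $O((\ell^{-13}\omega\delta^{-m})^N)$. So $\bg_\tau$ is exceptional with probability
\[
O\bigl(\omega^{-m_1}(\zeta^\alpha\ell^{-14})^N\bigr)=O(\omega^{-m_1}\ell^{2N}).
\]
Since $\omega$ is a fixed power of $\ell$, this tends to $0$ if $N$ is large enough.
\end{proof}

\section{Deduction of the main results}

Let $b_n$ be as in Theorem~\ref{thm:extra}. Cover the metrics with $-b_n^2<K<-1$ by open sets $\cO$ as above, each with some $b<b_n$. Let $\cU$ consist of the $C_*(n,b)$-rough metrics in these sets, together with their constant multiples. By Theorem~\ref{thm:generic}, $\cU$ is open and dense in $\cM$. Our assertions are unaffected by rescaling, so we may assume that the metric is rough.

\begin{proof}[Proof of the first assertion of Theorem~\ref{thm:main}]
We show, by downward induction on $k$, that every $k$-invariant probability measure $\lambda$ projects to $\mu$.

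Let $k=d$, so that $Y_d=X$. Each measure $(g_{-t})_*\lambda$ is $d$-invariant. Using a fixed partition of unity, we write it as an average of probability measures on unstable plaques whose densities lie in a fixed compact family of continuous functions. The images of these plaque measures under $g_t$ converge uniformly to $\mu$. This follows in the usual way from mixing, by thickening the plaques in the weak stable direction. Hence $\lambda=\mu$.

Let $k<d$, and let $E'(y)$ be the largest subspace preserving $\lambda_y$. It is measurable and constant along leaves. By Theorem~\ref{thm:extra} its dimension exceeds $k$ almost everywhere. Restrict $\lambda$ to the set where this dimension is $k'$, and push it forward by $(x,E)\mapsto(x,E'(x,E))$. On each plaque, the conditional measures of the image are averages of measures which are invariant in the direction $E'$. So the image is $k'$-invariant. It has the same projection to $X$ as the restriction, and the induction hypothesis applies.
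\end{proof}

\begin{proof}[Proofs of Theorems~\ref{thm:robust} and~\ref{thm:basic}]
By \eqref{eq:trans}, finitely many disjoint compact intervals on which $v\neq0$ cover all but an arbitrarily small part of $I$. So we may assume that $v$ vanishes nowhere. By Theorem~\ref{thm:invariant} and the compactness of $Y_1$, every limit of the measures in Theorem~\ref{thm:robust} is the projection of a horocycle invariant probability measure. It therefore equals $\mu$. Theorem~\ref{thm:basic} is the case $\psi_j=\psi$.
\end{proof}

\begin{proof}[Proof of \eqref{eq:horo}]
Choose $t$ with $\abs{TD_{-t}v}=1$. Then $t\geq\frac12\log T$, and the segment in \eqref{eq:horo} is the image under $g_t$ of a unit horocycle segment. The unit segments form a compact subset of $C^2([0,1],X)$. So Theorem~\ref{thm:robust} gives the uniform convergence.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:birkhoff}]
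Again we may assume that $v$ vanishes nowhere. Let $\cP_j$ be the partition of $I$ into the maximal dyadic subintervals $I'$ with $\abs{I'}\sup_{I'}\abs{D_jv}\leq1$. These partitions are nested. By Proposition~\ref{prop:straight}, as $j\to\infty$ the curves $g_j\psi|_{I'}$, $I'\in\cP_j$, approach affinely parametrized horocycle segments of length $\asymp1$.

Let $f\in C(X)$ have integral $0$, and put $F_j(s)=\int_j^{j+1}f(g_t\psi(s))\,dt$. Given $\gamma>0$, choose a large integer $T$. Then $F_j$ is within $\gamma$ of $\mathbb E(F_j\mid\cP_{j+T})$, by uniform continuity. Also $\abs{\mathbb E(F_j\mid\cP_{j-T})}\leq\gamma$ for large $j$, by \eqref{eq:horo}. Along each residue class modulo $2T$, the differences of these two conditional expectations form a bounded martingale difference sequence. By the strong law of large numbers,
\[
\limsup_{J\to\infty}\ \Bigl|\frac1J\sum_{j<J}F_j\Bigr|\leq2\gamma\quad\text{almost everywhere.}
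\]
Let $\gamma\to0$, and let $f$ run through a countable dense set.
\end{proof}

\end{document}
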